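# Spectral determinants of quantum curves as τ-functions of the Hirota–Miwa equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every convex lattice polygon with an interior lattice point and every $\hbar>0$, we prove that the spectral determinant of the quantum curve continues meromorphically in the logarithms of its boundary parameters. Up to a factor independent of the interior coefficients, it solves the Hirota–Miwa equation with an explicit quasi-periodicity. This proves the conjecture of Bonelli, Grassi and Tanzini for toric curves of every genus. We also obtain a Riemann–Hilbert correspondence for $q$-difference systems with $|q|=1$, with no Diophantine condition.

## 0 Introduction

The τ-functions of the birational Weyl group actions of Noumi and Yamada [NY] are regular because they are Plücker coordinates in the sense of Sato. Kuroki [Ku] quantized them, proved their regularity, and tested his definition against the Hirota–Miwa equation. He also noted that no τ-functions were known for a second family of quantum birational Weyl group actions, which Hasegawa [Ha] had built for the $q$-Painlevé equations.

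Two kinds of τ-functions have since been attached to that family. The algebraic ones are constructed in [BGM1] and [MY]. In [MY] they are given by polynomials in two $q$-commuting variables, that is, by quantum curves. The analytic ones are the Fredholm determinants of quantum curves, which Hasegawa's transformations preserve. These are ordinary functions, and they were conjectured to solve the $q$-Painlevé equations. We prove this by showing that they too are Plücker coordinates.

### 0.1 The conjecture

Fix $\hbar>0$. Put $y=-i\hbar\,d/dx$ and $E(v)=e^{v_1x+v_2y}$ for $v\in\mathbb R^2$. With $v\wedge w=v_1w_2-v_2w_1$, we have

$$E(v)\psi(x)=e^{v_1(x-iv_2\hbar/2)}\psi(x-iv_2\hbar),\qquad E(v)E(w)=e^{i\hbar\, v\wedge w/2}E(v+w).\tag{0.1}$$

Let $N$ be a convex lattice polygon with $0$ in its interior. Starting from a vertex $v_0$, cut its boundary counterclockwise into primitive vectors $\eta_1,\dots,\eta_\ell$. Let $\xi\in\mathbb C^\ell$ satisfy $\sum\xi_\alpha=0$. Define coefficients $c_n$ at the boundary lattice points by $c_{v_0}=1$ and by

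$$\sum_k c_{v+k\eta}z^k=c_v\prod_{\eta_\alpha=\eta}(1+e^{\xi_\alpha}z)$$

on the edge leaving the vertex $v$ in the direction $\eta$. The *quantum curve* and its *spectral determinant* are

$$H(\xi,\kappa)=\sum_{n\in\partial N}c_nE(n)+\sum_{n\in\operatorname{int}N}\kappa_nE(n),\qquad \Xi(\xi,\kappa)=\det\bigl(H(\xi,\kappa)H(\xi,0)^{-1}\bigr).$$

The sums run over lattice points. The determinant was introduced in [GHM] and [CGM]. It is initially defined for real $\xi$, where $H(\xi,0)$ is a positive operator on $L^2(\mathbb R)$ (Definition 2.2).

Bonelli, Grassi and Tanzini [BGT2] conjectured that $\Xi$ is a τ-function, up to a factor independent of $\kappa$. Their basic example is

$$D(\mu,\kappa)=\det\bigl(1+\kappa\,(e^y+e^{-y}+e^x+e^{\mu-x})^{-1}\bigr).$$

Here the conjecture is the $q$-Painlevé III$_3$ equation

$$(1+e^{\pi\mu/\hbar})\,D(\mu+2\pi i,\kappa)\,D(\mu-2\pi i,\kappa)=D(\mu,\kappa)^2+e^{\pi\mu/\hbar}D(\mu,-\kappa)^2.\tag{0.2}$$

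They tested it at low orders in $\kappa$, and a scaling limit is proved in [BGT1]. Relations of $q$-Painlevé VI type were found and tested in [BGKNT] and [MN]. These works rely on explicit integral kernels such as those of [KM] and [KMZ], which are available only for special curves. We know of no earlier proof for a general polygon.

### 0.2 Results

Write $|d|=\sum d_\alpha$ for $d\in\mathbb Z^\ell$, and let $\epsilon_\alpha$ be the standard basis. We show that $\Xi$ continues meromorphically to all complex $\xi$ (Theorem 2.5). For generic $\xi$ we then construct nonzero numbers $Z(d)$, independent of $\kappa$, and put

$$\tau(d)=Z(d)\,\Xi(\xi+2\pi i d,\kappa)\qquad(|d|=0).$$

Our main result, Theorem 2.6, states that $\tau$ solves the Hirota–Miwa equation

$$\tau_{\alpha\beta}\tau_{\gamma\delta}-\tau_{\alpha\gamma}\tau_{\beta\delta}+\tau_{\alpha\delta}\tau_{\beta\gamma}=0\qquad(\alpha<\beta<\gamma<\delta),\tag{0.3}$$

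where $\tau_{\alpha\beta}=\tau(d+\epsilon_\alpha+\epsilon_\beta)$ and $|d|=-2$. It also gives an explicit quasi-periodicity of $\tau$ under a lattice of rank two. The theorem holds for every $N$ and every $\hbar>0$.

Such quasi-periodic reductions of (0.3) are the bilinear forms of the non-autonomous cluster systems of [BGM1] and [BGM2]. For polygons with one interior point they give the toric $q$-Painlevé equations. For parallelograms with primitive sides we eliminate $Z$ and obtain (0.2) together with its analogues in higher genus (Corollary 2.7).

We do not give a closed formula for $Z$ in general, and we do not treat the non-toric types $E_7^{(1)}$ and $E_8^{(1)}$. Nor do we prove the topological string formula for $\Xi$ conjectured in [GHM].

The main obstacle is that $H\psi=0$ is a $q$-difference equation with $|q|=1$. Birkhoff's theory [Bi] excludes this case, and formal solutions can diverge because of small denominators [DV]. We use formal solutions only to finite order and correct them on a strip. The argument runs as follows:

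$$\begin{aligned}&\text{fundamental solutions of exponential growth in strips exist}\\ &\implies\text{the solutions of }H\psi=0\text{ form a point of the Sato Grassmannian}\\ &\implies\text{the continuations of }\Xi\text{ are its Plücker coordinates}\\ &\implies\text{the Hirota–Miwa equation.}\end{aligned}$$

The first step also gives an equivalence between $q$-difference systems and their modular duals (Theorem 1.4).

Several ideas come from elsewhere. Krichever [Kr] studied difference equations through Riemann–Hilbert problems on a strip. Modular duality is due to Faddeev [Fa], and it is applied to particular difference equations in [KS] and [GW]. The description of τ-functions by Grassmannians, determinants and changes of lattices follows [SW], [Pa] and [AB].

### 0.3 Conventions

We put

$$\theta=2\pi/\hbar,\quad q=e^{i\hbar},\quad X=e^x,\quad \tilde X=e^{\theta x},\quad \sigma\psi(x)=\psi(x-i\hbar),\quad\tilde\sigma\psi(x)=\psi(x-2\pi i).$$

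A *strip* is horizontal and of finite width, and $S_0=\{-\hbar<\operatorname{Im}x<0\}$. A holomorphic function on an open strip is *Hardy* if its $L^2$ norms on horizontal lines are bounded. It is *tempered* if this holds after multiplication by some $e^{-C|\operatorname{Re}x|}$.

We use the following standard facts without comment. Tempered functions have locally square integrable boundary values. Two such functions on adjacent strips continue each other across any interval where their boundary values agree. Bounds in $L^2$ give pointwise bounds on smaller strips. The domain of $e^y$ is the Hardy space of $S_0$.

## 1 Difference equations with $|q|=1$

### 1.1 Solutions on a half-plane

**Lemma 1.1.** *Let $\Omega=\omega+J$, where $\omega\in\mathbb R\setminus\theta\mathbb Z$ and $J$ is a nilpotent matrix. There is a linear operator $C_\Omega$ with the following property. If $e^{\Omega x}g\in L^2(\mathbb R)$, then $c=C_\Omega g$ satisfies $\sigma c-c=g$ on $\mathbb R$, and $e^{\Omega x}c$ is Hardy on $S_0$ with norm at most a constant times $\|e^{\Omega x}g\|$.*

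*Proof.* For $c'=e^{\Omega x}c$ the equation reads $(e^{i\hbar\Omega}e^y-1)c'=e^{\Omega x}g$. Since $e^{i\hbar\omega}\ne1$, the Fourier multiplier $(e^{i\hbar\Omega}e^y-1)^{-1}$ is $O((1+e^y)^{-1})$ for real $y$. □

**Lemma 1.2.** *Let $A\in GL_r(\mathbb C(X))$, let $K>0$, and let $S$ be an open strip containing $\overline{S_0}$. Let $\Phi$ be an entire matrix. Assume that $\Phi$ and $\sigma\Phi$ are invertible for large $\operatorname{Re}x$ in $S$, and that there*

$$B:=(\sigma\Phi)^{-1}A\Phi-1=O(e^{-(K+1)\operatorname{Re}x}).$$

*Then $\sigma\Psi=A\Psi$ has an invertible holomorphic solution on a right half-plane such that $\Psi=\Phi\,(1+O(e^{-K\operatorname{Re}x}))$ on closed substrips of $S$.*

*Proof.* Choose $\omega\in(K,K+1)\setminus\theta\mathbb Z$. For large $R$ the map

$$Y\longmapsto C_\omega\bigl(\mathbf 1_{x>R}\,B(1+Y)\bigr)$$

is a contraction on the space of matrices $Y$ with $e^{\omega x}Y$ Hardy on $S_0$. Its fixed point satisfies

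$$1+\sigma Y=(1+B)(1+Y)\tag{1.1}$$

for real $x>R$. Hence $\Psi=\Phi(1+Y)$ satisfies $\sigma\Psi=A\Psi$ on this half-line, and the equation continues $\Psi$ to $\operatorname{Re}x>R$. By (1.1), the bound on $Y$ propagates from $S_0$ to $S$. Thus $\Psi$ is invertible far to the right in $\overline{S_0}$, and therefore on a right half-plane. □

The same statement holds on a left half-plane.

### 1.2 The Riemann–Hilbert correspondence

Let $\mathcal M$ be the ring of meromorphic functions on $\mathbb C$ that have finitely many poles and at most exponential growth in each strip. By Liouville's theorem,

$$\mathcal M^\sigma=\mathbb C(\tilde X),\qquad\mathcal M^{\tilde\sigma}=\mathbb C(X).$$

**Lemma 1.3.** *Assume that $\sigma\Psi=A\Psi$ has invertible holomorphic solutions $\Psi_+$ and $\Psi_-$ on a right and a left half-plane, and that they and their inverses have at most exponential growth in strips. Then it has a solution $\Psi\in GL_r(\mathcal M)$. If $A\in GL_r(\mathbb C[X^{\pm1}])$, then $\Psi^{\pm1}$ can be taken entire.*

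*Proof.* Choose a line $\operatorname{Im}x=y_0$ containing no pole of $A^{\pm1}$. Use $A$ to glue the trivial bundle along the two sides of the strip $y_0-\hbar\le\operatorname{Im}x\le y_0$. This gives a holomorphic vector bundle on $\mathbb C^*$, with coordinate $\tilde X$, whose sections are the solutions on that strip.

The frames $\Psi_\pm$ extend the bundle to $\mathbb P^1$. By the Birkhoff–Grothendieck theorem, it has a frame $\Psi$ over $\mathbb C^*$ that is meromorphic at $0$ and $\infty$. Continue $\Psi$ to $\mathbb C$ by the equation. Each strip is reached after finitely many multiplications by shifts of $A^{\pm1}$, which proves both assertions. □

**Theorem 1.4.** *Let $\hbar/2\pi$ be irrational. For every $A\in GL_r(\mathbb C(X))$, the system $\sigma\Psi=A\Psi$ has a solution $\Psi\in GL_r(\mathcal M)$. The assignment*

$$A\longmapsto\tilde A=(\tilde\sigma\Psi)^{-1}\Psi$$

*is an equivalence between the tensor categories of difference systems over $(\mathbb C(X),\sigma)$ and over $(\mathbb C(\tilde X),\tilde\sigma)$.*

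*Proof.* We use the formal classification for $q$ not a root of unity ([Pr], [vdPS, Chapter 12]). It gives an integer $m\ge1$ and $F\in GL_r(\mathbb C((X^{-1/m})))$ such that $(\sigma F)^{-1}AF$ is block diagonal, with blocks $X^sC$, where $s\in\frac1m\mathbb Z$ and $C$ is constant.

The block diagonal system has a solution $\Phi_0$ with blocks $\exp(isx^2/2\hbar+C'x)$, where $C'$ is constant. Since $\hbar$ is real, $\Phi_0^{\pm1}$ has at most exponential growth in strips. Given $S$ and $K$, the product of a sufficiently long truncation of $F$ with $\Phi_0$ therefore satisfies the hypothesis of Lemma 1.2. The same holds at $X=0$, and Lemma 1.3 gives $\Psi$.

The matrix $\tilde A$ is $\sigma$-invariant, so it is rational in $\tilde X$. A morphism $G$, with $(\sigma G)A_1=A_2G$, is sent to $\Psi_2^{-1}G\Psi_1$. This construction respects tensor products. Finally,

$$\tilde\sigma(\Psi^{-1})=\tilde A\,\Psi^{-1}.$$

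Hence the same construction with the periods $\hbar$ and $2\pi$ exchanged is a quasi-inverse. □

From now on $\hbar>0$ is again arbitrary.

### 1.3 Formal solutions of the quantum curve

After a transformation in $SL_2(\mathbb Z)$, we may assume that $N$ has no horizontal edge. The transformation is implemented by a unitary operator, so it does not change $\Xi$.

Let $j_-<0<j_+$ be the extreme values of $v_2$ on $N$, and put $r=j_+-j_-$. Then

$$H=\sum_{j=j_-}^{j_+}P_j(X)\sigma^j,$$

where $P_{j_\pm}$ are monomials. The equation $H\psi=0$ is equivalent to a system for $(\sigma^j\psi)_{j_-<j\le j_+}$ with matrix $A\in GL_r(\mathbb C[X^{\pm1}])$.

Consider an edge with primitive vector $\eta=(a,b)$. Put $s=a/b$ and $h=\max_{v\in N}v\wedge\eta$. This maximum is attained exactly on the edge. We attach the edge to $x=+\infty$ if $b>0$, and to $x=-\infty$ if $b<0$. For the segment $\eta_\alpha$ we write $b_\alpha$ and $h_\alpha$. Define

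$$u(\zeta)=\exp\Bigl(-\frac{i}{\hbar b}\Bigl(\frac{ax^2}2+\zeta x\Bigr)\Bigr).$$

Then $u(\zeta+i\hbar w)=e^{wx/b}u(\zeta)$, and (0.1) gives

$$E(v)u(\zeta)=\exp\Bigl(-\frac{v_2}b\Bigl(\zeta+\frac{i\hbar}2\,v\wedge\eta\Bigr)\Bigr)\,u(\zeta+i\hbar\,v\wedge\eta).\tag{1.2}$$

A *formal series* on the edge is a sum $\sum_\zeta p_\zeta(x)u(\zeta)$ with polynomial coefficients and with finitely many terms in each half-plane $\operatorname{Im}\zeta>-C$.

If the edge starts at $v$, the terms of $H$ on it add up to

$$c_vE(v/2)\prod_{\eta_\alpha=\eta}\bigl(1+e^{\xi_\alpha}E(\eta)\bigr)\,E(v/2).$$

For a polynomial $p$ we therefore have a finite sum

$$H\bigl(p\,u(\zeta)\bigr)=\sum_{m\ge0}(L_{m,\zeta}\,p)\;u\bigl(\zeta+i\hbar(h-m)\bigr),$$

where the $L_{m,\zeta}$ are difference operators with constant coefficients. Up to a shift and a nonzero scalar, $L_{0,\zeta}$ equals $L(\zeta+i\hbar b\,\partial_x)$, where

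$$L(\zeta)=\prod_{\eta_\alpha=\eta}\bigl(1+e^{\xi_\alpha-\zeta-i\hbar h/2}\bigr).$$

The zeros of $L$ are

$$\zeta_{\alpha,k}=\xi_\alpha-\tfrac{i\hbar}2h_\alpha+\pi i(2k-1)\qquad(k\in\mathbb Z).\tag{1.3}$$

The operator $L_{0,\zeta}$ is surjective on polynomials. Its kernel consists of the polynomials of degree less than $\operatorname{ord}_\zeta L$. For each zero $\zeta$ and each $n<\operatorname{ord}_\zeta L$, we can thus construct recursively a formal solution

$$\frac{x^n}{n!}\,u(\zeta)+\sum_{m\ge1}p_m(x)\,u(\zeta-i\hbar m).$$

We call these the *basic solutions*. We choose them compatibly with multiplication by $\tilde X$, which shifts $\zeta$ by $2\pi ib$. In any formal solution, a term with maximal $\operatorname{Im}\zeta$ is killed by $L_{0,\zeta}$. Hence every formal solution is a unique, possibly infinite, combination of basic solutions.

Let $\mathcal K_\pm$ be the direct sum of the spaces of formal solutions on the edges attached to $\pm\infty$, and put $\mathcal K=\mathcal K_+\oplus\mathcal K_-$. An edge with $l$ segments has $l|b|$ zeros modulo $2\pi ib$, counted with multiplicity. Therefore $\mathcal K_\pm$ has dimension $r$ over $\mathbb C((\tilde X^{\mp1}))$.

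Choose representatives of these zeros on the edges attached to $+\infty$. Let $\phi_1,\dots,\phi_r$ be truncations of the corresponding basic solutions, ordered so that their slopes satisfy $s_1\ge\dots\ge s_r$. Put $j_\nu=j_-+\nu$. The right boundary of $N$ is the graph $v_1=\rho(v_2)$ of a function with slope $s_\nu$ on $[j_\nu-1,j_\nu]$.

Let $U=\bigoplus_\zeta u(\zeta)e^{J_\zeta x}$, where $J_\zeta$ is the nilpotent Jordan block of size $\operatorname{ord}_\zeta L$.

**Lemma 1.5.** *Write $(\sigma^j\phi_\nu)_{j_-<j\le j_+,\ 1\le\nu\le r}=MU$. As $\operatorname{Re}x\to+\infty$ in any strip, the following hold.*

1. *$M_{j\nu}=e^{-js_\nu x}(M^0_{j\nu}+o(1))$ for some constants $M^0_{j\nu}$.*
2. *$\det M\sim C\exp(-x\sum_\nu j_\nu s_\nu)$ with $C\ne0$.*
3. *The $\nu$-th entry of the last column of $P_{j_+}^{-1}M^{-1}$ is $O(|e^{-hx/b}|)$, where $h$ and $b$ belong to the edge of $\phi_\nu$.*

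*Proof.* Part 1 follows from (1.2). In the block of $\zeta$, the $j$-th row of $M^0$ is the first row of

$$e^{i\hbar sj^2/2}\bigl(e^{-\zeta/b}e^{-i\hbar J_\zeta}\bigr)^j.$$

By the rearrangement inequality, the dominant terms of $\det M$ pair the row $j_\nu$ with a column of slope $s_\nu$. Up to a nonzero factor, their total coefficient is a product of confluent Vandermonde determinants, one for each edge. On each edge the nodes $e^{-\zeta/b}$ are distinct. This proves part 2.

The same inequality bounds the cofactors. By Cramer's rule, the entry in part 3 grows at most at the exponential rate

$$j_\nu s_\nu+\sum_{\nu'>\nu}s_{\nu'}-\rho(j_+)=j_\nu s_\nu-\rho(j_\nu)=-h/b.\qquad\square$$

The corresponding statements at $-\infty$ hold with the left boundary of $N$.

### 1.4 A point of the Sato Grassmannian

A finite sum of terms $p(x)e^{icx^2+\lambda x}$, with distinct pairs $(c,\lambda)\in\mathbb R\times\mathbb C$, lies in $L^2(0,\infty)$ only if each term does. Indeed, the dominant terms are orthogonal in mean square. In particular, asymptotic expansions in formal series are unique.

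Let $V=V_\kappa$ be the space of entire functions $\psi\in\mathcal M$ with $H(\xi,\kappa)\psi=0$.

**Proposition 1.6.** *Every holomorphic solution on a right half-plane, of at most exponential growth in strips, has an asymptotic expansion in $\mathcal K_+$ valid in every strip. The same holds on the left. The $\mathbb C[\tilde X^{\pm1}]$-module $V$ is free of rank $r$, and expansion takes a basis of $V$ to a basis of each of $\mathcal K_\pm$.*

*Proof.* Let $\Phi=(\sigma^j\phi_\nu)$. By Lemma 1.5, the growth rate of $\Phi^{-1}$ on a given strip is bounded independently of the truncation. The decay rate of $H\phi_\nu$ tends to infinity with the length of the truncation. So Lemma 1.2 applies for all $S$ and $K$. It gives true solutions $\psi_1,\dots,\psi_r$ that agree with the $\phi_\nu$ to any prescribed exponential order on a prescribed strip.

Any solution as in the statement equals $\sum c_\nu\psi_\nu$, where the $c_\nu$ are $\sigma$-invariant and of at most exponential growth. They are therefore meromorphic at $\tilde X=\infty$. By Cramer's rule, their pole orders are bounded independently of $K$ and $S$. Letting $K$ and $S$ grow gives the expansion.

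For large $K$ the expansions of the $\psi_\nu$ form a basis of $\mathcal K_+$. The assertions on $V$ now follow from Lemma 1.3. □

We regard $V$ as a subspace of $\mathcal K$. Let $\mathcal L=\mathcal L_+\oplus\mathcal L_-$, where $\mathcal L_\pm$ is a $\mathbb C[[\tilde X^{\mp1}]]$-lattice in $\mathcal K_\pm$. The pair $(V,\mathcal L)$ defines a vector bundle on $\mathbb P^1$, whose cohomology groups are

$$V\cap\mathcal L\qquad\text{and}\qquad\mathcal K/(V+\mathcal L).\tag{1.4}$$

In particular, these spaces are finite-dimensional.

Call $\xi$ *nonresonant* if $e^{\xi_\alpha-\xi_\beta}\notin q^{\mathbb Z}$ whenever $\alpha\ne\beta$ and $\eta_\alpha=\eta_\beta$. For such $\xi$ the zeros (1.3) are simple, and $\zeta_{\alpha,k}-i\hbar m$ is a zero only when $q^m=1$. In that case we impose $p_m(0)=0$.

This determines a unique basic solution $\hat u_{\alpha,k}$ with leading term $u(\zeta_{\alpha,k})$. Its coefficients are polynomial in $\kappa$ and meromorphic in $\xi$, with denominators that vanish only at resonant $\xi$. For $d\in\mathbb Z^\ell$, let $\mathcal K(d)$ be the pair of lattices formed by all combinations of the $\hat u_{\alpha,k}$ with $k\le d_\alpha$.

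**Lemma 1.7.** *For nonresonant $\xi$,*

$$\dim\bigl(V\cap\mathcal K(d)\bigr)-\dim\mathcal K/\bigl(V+\mathcal K(d)\bigr)=|d|.$$

*Proof.* Raising one $d_\alpha$ by $1$ raises the left side by $1$. By Riemann–Roch, it suffices to show that the bundle for $d=0$ has degree $-r$.

Let $W=\det(\sigma^j\psi_\nu)$ for a basis of $V$. It has no zeros, and $\sigma W/W$ is a monomial in $X$. Dividing by an exponential solution of the same equation gives a unit of $\mathbb C[\tilde X^{\pm1}]$. Thus $W=Ce^{icx^2+\lambda x}$ with $c$ real. On the line $\operatorname{Im}x=\hbar/2$, it follows that $|W|$ is a constant times $e^{\gamma\operatorname{Re}x}$ for some $\gamma$.

The lattices $\mathcal K_\pm(0)$ have bases $\hat u_{\alpha,k}$ with $-|b_\alpha|<k\le0$. On the same line, the corresponding determinants have size $e^{\gamma_\pm\operatorname{Re}x}$ as $\operatorname{Re}x\to\pm\infty$. Lemma 1.5 and (1.3) give

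$$\pm\gamma_\pm=\sum_{\pm b_\alpha>0}\Bigl(\frac{\operatorname{Im}\xi_\alpha-\pi|b_\alpha|}\hbar-\frac{h_\alpha}2\Bigr)-\int v_2\,dv_1,$$

where the integral runs counterclockwise along the right or the left boundary. We have

$$\sum\xi_\alpha=0,\qquad\sum|b_\alpha|=2r,\qquad\tfrac12\sum h_\alpha=\operatorname{Area}N=-\oint v_2\,dv_1.$$

Hence $\gamma_+-\gamma_-=-r\theta$. The determinant bundle has the local generators $\tilde X^{(\gamma_\pm-\gamma)/\theta}W$ at $\infty$ and $0$. Its degree is therefore $(\gamma_+-\gamma_-)/\theta=-r$. □

## 2 Spectral determinants

### 2.1 Definition of the spectral determinant

Regard $E(v)$ as a positive self-adjoint operator on $L^2(\mathbb R)$. Let $\Delta$ be a convex polygon or segment containing $0$. Define $D(\Delta)$ as the intersection of the domains of the $E(v)$ over the vertices $v$ of $\Delta$, with squared norm $\sum_v\|E(v)\psi\|^2$.

Let $\mathcal S$ be the space of entire functions that decay faster than every exponential in every strip. Call an operator *smoothing* if it belongs to every Schatten class $S_p$, $p>0$.

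**Lemma 2.1.** *The space $D(\Delta)$ is a Hilbert space in which $\mathcal S$ is dense. The maps $E(v):D(\Delta)\to L^2$ have norm at most $1$ for $v\in\Delta$, and they are smoothing for $v$ in the interior of $\Delta$ in $\mathbb R^2$.*

*Proof.* For $\psi\in\operatorname{Dom}E(v)$, the function $\psi_\varepsilon=e^{-\varepsilon x^2}e^{-\varepsilon y^2}\psi$ lies in $\mathcal S$, and

$$E(v)\psi_\varepsilon=e^{-\varepsilon(x-iv_2\hbar)^2}e^{-\varepsilon(y+iv_1\hbar)^2}E(v)\psi\longrightarrow E(v)\psi\qquad(\varepsilon\to0).$$

This proves density, and shows that $\mathcal S$ is a core for each $E(v)$.

For $\psi\in\mathcal S$ and real $z$ we have $\|E(v+zw)\psi\|=\|E(w)^zE(v)\psi\|$. By the spectral theorem, this is a log-convex function of $z$. The norm bounds follow, and so does completeness.

If $v$ is interior, then $e^{\pm\varepsilon x}E(v)$ and $e^{\pm\varepsilon y}E(v)$ are bounded on $D(\Delta)$ for small $\varepsilon$. Hence $E(v)$ maps $D(\Delta)$ continuously into the Schwartz space. It therefore factors through $(1+x^2+y^2)^{-k}$ for every $k$. □

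Put $Q=D(N/2)$, and let $Q^*$ be its antidual. Interpret each $E(n)$ as the form $\langle E(n/2)\,\cdot\,,E(n/2)\,\cdot\,\rangle$. Then $H(\xi,\kappa)$ becomes an operator $H_Q(\kappa):Q\to Q^*$.

For real $\xi$ all $c_n$ are positive, so $H_Q(0)$ is invertible. It is the form of the Friedrichs extension of $H(\xi,0)$ from $\mathcal S$. By Lemma 2.1, the difference $H_Q(\kappa)-H_Q(0)$ is smoothing.

**Definition 2.2.** For real $\xi$, put $\Xi(\xi,\kappa)=\det\bigl(H_Q(\kappa)H_Q(0)^{-1}\bigr)$.

The next lemma allows us to compute this determinant on other spaces.

**Lemma 2.3.** *Let $T_k(\kappa):\mathcal X_k\to\mathcal Y_k$, $k=1,2$, be polynomial families of bounded operators between Hilbert spaces. Assume that $T_k(0)$ is invertible and that $T_k(\kappa)-T_k(0)$ is smoothing. Suppose that*

$$T_2(\kappa)\,\iota(\kappa)=\jmath\,T_1(\kappa),$$

*where $\iota(\kappa)$ is a polynomial family of bounded injections and $\jmath$ is bounded with dense range. Then*

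$$\det\bigl(T_1(\kappa)T_1(0)^{-1}\bigr)=\det\bigl(T_2(\kappa)T_2(0)^{-1}\bigr).$$

*Proof.* Restricting to a line through $0$, we may take $\kappa\in\mathbb C$. For $0<p\le1$, Weyl's inequality gives $\log|\det(1+T)|\le C_p\|T\|_p^p$. Both determinants are therefore entire of order zero, and both equal $1$ at $0$. By Hadamard's theorem, it suffices to compare their zeros with multiplicities.

Both operators are Fredholm of index zero. At each point $\kappa_0$, the map $\iota$ is injective on their kernels and $\jmath$ is surjective on their cokernels. A count of dimensions shows that both induced maps are bijective.

By the five lemma and induction on $m$, the same holds over $\mathbb C[\kappa]/(\kappa-\kappa_0)^m$. For large $m$, the dimension of the kernel over this ring is the order of the determinant at $\kappa_0$. To see this, reduce to a finite matrix by a Schur complement and take its Smith normal form. □

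### 2.2 Fredholm realizations of the quantum curve

Let $I_t=[-t,t]\times\{0\}$. Take $t$ so large that $N+I_t$ contains $\{0\}\times[j_-,j_+]$, and put

$$L_t=D(I_t)=\{f\mid e^{t|x|}f\in L^2\},\qquad D_t=D(N+I_t).$$

By Lemma 2.1, $H:D_t\to L_t$ is bounded and its interior terms are smoothing.

Let $\Sigma=\{-j_+\hbar<\operatorname{Im}x<-j_-\hbar\}$. We say that $\psi$ is *small at $+\infty$* if, for some $R$,

$$\sup_{v\in N}\bigl\|e^{t|x|}E(v)\psi\bigr\|_{L^2(R,\infty)}<\infty,$$

where $E(v)$ is given by (0.1). Smallness at $-\infty$ is defined in the same way. The space $D_t$ consists of the tempered functions on $\Sigma$ that are small at both ends. One inclusion follows from Lemma 2.1 and the Paley–Wiener theorem. The other follows by shifting contours against the core $\mathcal S$.

For a term $p(x)u(\zeta)$ on an edge, put

$$\omega(\zeta)=t+\frac{h+\operatorname{Im}\zeta/\hbar}{|b|}.$$

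By (1.2), a nonzero term is small at its own end exactly when $\omega(\zeta)<0$. Call $t$ *admissible* if $\omega$ is nonzero at all the zeros (1.3). This excludes only a discrete set of $t$. Let $\mathcal K_t$ be the pair of lattices generated by the basic solutions with $\omega<0$.

Put $\chi(x)=\pi^{-1/2}\int_{-\infty}^xe^{-z^2}dz$. For each remaining basic solution, choose a truncation whose omitted terms all have $\omega<0$. Multiply it by $\chi(\pm x)$ if its edge is attached to $\pm\infty$. We call the resulting entire function $\varphi$ a *quasi-mode*. Since $\chi$ approaches $0$ and $1$ at a Gaussian rate in strips, we have $H\varphi\in L_t$.

**Proposition 2.4.** *Let $\xi$ be arbitrary and $t$ admissible. Let $D_t^\sharp$ be the space of tempered functions $\psi$ on $\Sigma$ with $H\psi\in L_t$.*

1. *The map $H:D_t^\sharp\to L_t$ is surjective, with kernel $V$.*
2. *The quasi-modes form a basis of $D_t^\sharp/D_t$. Under the resulting isomorphism $D_t^\sharp/D_t\cong\mathcal K/\mathcal K_t$, an element of $V$ goes to its asymptotic expansion.*

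*Proof.* Since $P_{j_\pm}$ are monomials, a tempered solution of $H\psi=0$ continues, strip by strip, to an element of $V$. Likewise, a tempered solution on a half-strip continues to a half-plane.

We solve $H\psi=f$ by variation of constants. Let $\psi_1,\dots,\psi_r$ be solutions on $\mathbb C$, or on a half-plane, such that $\Psi=(\sigma^j\psi_\nu)_{j_-<j\le j_+}$ is invertible. Suppose that $c$ is tempered on $S_0$ and that

$$\sigma c-c=g:=\Psi^{-1}\,(0,\dots,0,f/P_{j_+})^{T}\tag{2.1}$$

on the relevant part of $\mathbb R$. Extend $c$ periodically off the lines $\operatorname{Im}x\in\hbar\mathbb Z$, and put $\psi=\sum\psi_\nu c_\nu$.

The jump of $\psi$ across $\operatorname{Im}x=-j\hbar$ is $\sum(\sigma^j\psi_\nu)g_\nu$, which vanishes for $j_-<j<j_+$. So $\psi$ is holomorphic across these lines. Taking boundary values from inside $\Sigma$, we get

$$H\psi=\sum_\nu(H\psi_\nu)\,c_\nu+P_{j_+}\sum_\nu(\sigma^{j_+}\psi_\nu)\,g_\nu=f.$$

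To prove part 1, take a basis of $V$. Then $e^{-C|x|}g\in L^2$ for some $C$. Split $g$ into its restrictions to the two half-lines, and solve (2.1) for each by Lemma 1.1.

To prove part 2, take the solutions $\psi_\nu$ on $\operatorname{Re}x>R$ from the proof of Proposition 1.6. For large $K$ and $S$, they satisfy the estimates of Lemma 1.5. Let $g_\zeta$ be the block of $\mathbf 1_{x>R}\,g$ belonging to $\zeta$, and put $\Omega=\omega(\zeta)+J_\zeta$.

Lemma 1.5(3) gives $e^{\Omega x}g_\zeta\in L^2$. The shift $\zeta\mapsto\zeta+2\pi ib$ preserves the zeros (1.3) and changes $\omega$ by $\theta$. Admissibility therefore gives $\omega(\zeta)\notin\theta\mathbb Z$, and we may put $c_\zeta=C_\Omega g_\zeta$.

For $v\in N$, the contribution of this block to $|e^{tx}E(v)\psi(x)|$ is at most

$$C\,\bigl|e^{\Omega x}c_\zeta(x-iv_2\hbar)\bigr|,$$

by (1.2) and the inequality $v\wedge\eta\le h$. This bound is in $L^2$, uniformly in $v$. We have thus found a solution of $H\psi=f$ on a half-strip that is small at $+\infty$.

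Any element of $D_t^\sharp$ differs from such a solution by a homogeneous solution. By Proposition 1.6, it becomes small at $+\infty$ after finitely many quasi-modes are subtracted. We do the same at $-\infty$. Since each quasi-mode is small at the opposite end, the quasi-modes span $D_t^\sharp/D_t$, compatibly with the expansions of elements of $V$.

Finally, a nontrivial combination of quasi-modes has a nonzero term with $\omega>0$ on some edge. Apply $e^{t|x|}E(v)$ with $v$ on that edge. By the observation at the beginning of Section 1.4, the result is not in $L^2$. So the quasi-modes are independent modulo $D_t$. □

Together with (1.4), this shows that $H:D_t\to L_t$ is Fredholm for every $\xi$ and every admissible $t$.

Now let $\xi$ be nonresonant and $|d|=0$. Choose an admissible $t$ with $\mathcal K_t\subset\mathcal K(d)$. Let $\varphi_{\alpha,k}$ be the quasi-mode of $\hat u_{\alpha,k}$, with the order of truncation independent of $\kappa$. Define

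$$T_d(\kappa):D_t\oplus\mathbb C^{n}\to L_t,\qquad(\psi,z)\longmapsto H\Bigl(\psi+\sum z_{\alpha,k}\varphi_{\alpha,k}\Bigr).$$

The sum runs over the $n$ pairs with $k\le d_\alpha$ and $\omega(\zeta_{\alpha,k})>0$. This is a polynomial family, and $T_d(\kappa)-T_d(0)$ is smoothing. By Proposition 2.4,

$$\ker T_d(\kappa)\cong V_\kappa\cap\mathcal K(d),\qquad\operatorname{coker}T_d(\kappa)\cong\mathcal K/\bigl(V_\kappa+\mathcal K(d)\bigr).\tag{2.2}$$

By Lemma 1.7, its index is zero.

### 2.3 Meromorphic continuation

**Theorem 2.5.** *The function $\Xi$ continues meromorphically to all complex $\xi$ with $\sum\xi_\alpha=0$. It is entire in $\kappa$, and its polar set is independent of $\kappa$. If $\xi$ is nonresonant, $|d|=0$ and $V_0\cap\mathcal K(d)=0$, then*

$$\Xi(\xi+2\pi id,\kappa)=\det\bigl(T_d(\kappa)T_d(0)^{-1}\bigr).\tag{2.3}$$

*Proof.* First, the right side of (2.3) does not depend on $t$ or on the truncations. For $t'\ge t$, apply Lemma 2.3 to the inclusions $D_{t'}^\sharp\subset D_t^\sharp$ and $L_{t'}\subset L_t$. The induced map $\iota$ is polynomial in $\kappa$, because each quasi-mode for $t'$ either lies in $D_t$ or differs from the one for $t$ by an element of $D_t$.

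Next, let $\xi$ be real and nonresonant, and let $d=0$. For $k\le0$,

$$\operatorname{Im}\zeta_{\alpha,k}+\hbar h_\alpha/2=\pi(2k-1)<0.$$

By (1.2), the quasi-modes occurring in $T_0$ lie in $Q$. We also have $D_t\subset Q$, and $L_t$ is dense in $Q^*$. These inclusions intertwine $T_0(\kappa)$ and $H_Q(\kappa)$, as one checks by shifting contours against the dense subspace $\mathcal S\subset Q$. Since $H_Q(0)$ is injective, so is $T_0(0)$, and it is then invertible. Lemma 2.3 proves (2.3) in this case.

Now fix any complex $\xi^0$ and a large $t$ admissible at $\xi^0$. On a small ball around $\xi^0$, we can use the same index set and the same orders of truncation in $T_0$. The resulting quasi-modes are meromorphic in $\xi$. Multiply them by a common denominator that depends only on $\xi$ and vanishes only at resonant points. This does not change the right side of (2.3).

We obtain a holomorphic family $T(\xi,\kappa)$. It is Fredholm on the whole ball by Proposition 2.4, and its index is zero by continuity. Choose an operator $B$ of finite rank such that $T(\xi^0,0)+B$ is invertible. On a smaller ball,

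$$F(\xi,\kappa)=\det\bigl(T(\xi,\kappa)\,(T(\xi,0)+B)^{-1}\bigr)$$

is holomorphic in $\xi$ and entire in $\kappa$.

At a nonresonant point, $F(\xi,0)\ne0$ if and only if $V_0\cap\mathcal K(0)=0$. This condition does not depend on the ball. If $F(\cdot,0)$ vanished identically on one ball, it would do so on every ball that meets it, and hence everywhere. The real case excludes this.

The meromorphic functions $F(\xi,\kappa)/F(\xi,0)$ equal the right side of (2.3), for $d=0$, on a dense set. They therefore agree on overlaps and define the continuation of $\Xi$.

Finally, replacing $\xi$ by $\xi+2\pi id$ leaves $H$ unchanged and replaces $\zeta_{\alpha,k}$ by $\zeta_{\alpha,k+d_\alpha}$. This gives (2.3) for every $d$. □

Let $\lambda$ be a real linear form on $\mathbb R^2$. Conjugation by a unitary translation of $(x,y)$ multiplies $E(n)$ by $e^{\lambda(n)}$. Hence $\Xi$ is invariant under

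$$\xi_\alpha\mapsto\xi_\alpha+\lambda(\eta_\alpha),\qquad\kappa_n\mapsto e^{\lambda(n-v_0)}\kappa_n.$$

By Theorem 2.5, this remains true for complex $\lambda$. For $m\in\mathbb Z^2$ and $\lambda(v)=2\pi i\,m\wedge v$, we obtain

$$\Xi(\xi+2\pi iw,\kappa)=\Xi(\xi,\kappa),\qquad w_\alpha=m\wedge\eta_\alpha.\tag{2.4}$$

### 2.4 Relation to Plücker coordinates

Call $\xi$ *generic* if it is nonresonant and $V_0\cap\mathcal K(d)=0$ for all $d$ with $|d|=0$. By the preceding proof, the other $\xi$ lie in a countable union of locally defined analytic hypersurfaces. Fix a generic $\xi$.

Order the $\hat u_{\alpha,k}$ first by $\alpha$ and then by increasing $k$. Suppose that $|d|=|d'|=0$ and $\mathcal K=V_\kappa\oplus\mathcal K(d')$. For $c\in\mathbb Z^\ell$ with $c\le d,d'$ componentwise, projection along $V_\kappa$ gives a map

$$\mathcal K(d)/\mathcal K(c)\longrightarrow\mathcal K(d')/\mathcal K(c).$$

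Let $\Pi_c(d,d')$ be its determinant in the ordered bases. These determinants are multiplicative under composition. Lowering $c_\alpha$ by one inserts the same vector into both bases, so

$$\Pi_{c-\epsilon_\alpha}(d,d')=(-1)^{\sum_{\beta<\alpha}(d_\beta-d'_\beta)}\,\Pi_c(d,d').\tag{2.5}$$

Assume that $\Xi(\xi,\kappa)\ne0$. Then $\mathcal K=V_\kappa\oplus\mathcal K(0)$ by (2.2) and (2.3). Define the *Plücker coordinates* of $V_\kappa$ by

$$p_\kappa(d)=\Pi_c(d,0),$$

where all $c_\alpha$ are even and sufficiently negative. By (2.5), they do not depend on $c$. Put $Z(d)=p_0(d)$. These numbers are nonzero because $\xi$ is generic.

Use the same $t$ for $T_0$ and $T_d$. The operator $R_\kappa=T_0(\kappa)^{-1}T_d(\kappa)$ is the identity on $D_t$. By Proposition 2.4, the map it induces on the quotient by $D_t$ is the projection along $V_\kappa$. Hence $\det R_\kappa=\pm p_\kappa(d)$, with a sign independent of $\kappa$. Taking determinants in

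$$T_d(\kappa)T_d(0)^{-1}=T_0(\kappa)\,R_\kappa R_0^{-1}\,T_0(0)^{-1}$$

and using (2.3), we obtain

$$Z(d)\,\Xi(\xi+2\pi id,\kappa)=\Xi(\xi,\kappa)\,p_\kappa(d).\tag{2.6}$$

### 2.5 Proof of the Hirota–Miwa equation

For $m\in\mathbb Z^2$ and $w_\alpha=m\wedge\eta_\alpha$, put

$$\Lambda_m(d)=(-1)^{\sum_{\beta<\alpha}d_\beta w_\alpha}\exp\Bigl(\frac{2\pi m_2}\hbar\sum_\alpha\frac{d_\alpha}{b_\alpha}\Bigl(\xi_\alpha-\frac{i\hbar h_\alpha}2+\pi i(d_\alpha+w_\alpha)\Bigr)\Bigr).$$

Recall that the coordinates have been chosen so that all $b_\alpha\ne0$.

**Theorem 2.6.** *Let $N$ be any convex lattice polygon with $0$ in its interior, let $\hbar>0$, and let $\xi$ be generic. Then the functions*

$$\tau(d)=Z(d)\,\Xi(\xi+2\pi id,\kappa)\qquad(|d|=0)$$

*are entire in $\kappa$ and satisfy the Hirota–Miwa equation (0.3). Moreover, for every $m\in\mathbb Z^2$,*

$$\tau(d+w)=Z(w)\,\Lambda_m(d)\,\tau(d).\tag{2.7}$$

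*Proof.* The functions are entire by (2.3). To prove (0.3), we may assume by continuity that $\Xi(\xi,\kappa)\ne0$. By (2.6), it is then enough to prove (0.3) for $p_\kappa$.

Let $|d|=-2$. Project the ordered basis of $\mathcal K(d)/\mathcal K(c)$ to $\mathcal K(0)/\mathcal K(c)$ along $V_\kappa$, and call the resulting list $\mathbf g$. Let $g_\alpha$ be the projection of $\hat u_{\alpha,d_\alpha+1}$, multiplied by $(-1)^{\sum_{\gamma>\alpha}d_\gamma}$. Then

$$p_\kappa(d+\epsilon_\alpha+\epsilon_\beta)=\det(\mathbf g,g_\alpha,g_\beta)\qquad(\alpha<\beta).$$

Equation (0.3) is the three-term Plücker relation for these determinants.

By (2.4), it suffices to prove (2.7) at $\kappa=0$, where $\tau=Z$. By (0.1), the operator $E(\theta m)$ commutes with $H$. It preserves $V_0$, and it commutes with asymptotic expansion because the expansions hold in every strip. By (1.2) and nonresonance,

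$$E(\theta m)\hat u_{\alpha,k}=\lambda_{\alpha,k}\,\hat u_{\alpha,k+w_\alpha}+\cdots,\qquad\lambda_{\alpha,k}=\exp\Bigl(-\frac{\theta m_2}{b_\alpha}(\zeta_{\alpha,k}+\pi iw_\alpha)\Bigr).$$

The omitted terms are multiples of $\hat u_{\alpha,k'}$ with $k'<k+w_\alpha$.

Thus $E(\theta m)$ carries $\mathcal K(d)$ onto $\mathcal K(d+w)$ and intertwines the projections along $V_0$. Taking determinants gives

$$\Pi_{c+w}(d+w,w)=\Pi_c(d,0)\prod_\alpha\prod_{k=1}^{d_\alpha}\lambda_{\alpha,k}^{-1}.$$

For $d_\alpha<0$, the inner product means the inverse of the product over $d_\alpha<k\le0$. By (2.5) and multiplicativity, the left side equals

$$(-1)^{\sum_{\beta<\alpha}d_\beta w_\alpha}\,Z(d+w)/Z(w).$$

Substituting (1.3) and $\sum_{k=1}^{d_\alpha}(2k-1)=d_\alpha^2$ gives (2.7). □

Up to roots of unity, $\Lambda_m(d)$ is a product of rational powers of $\tilde q=e^{4\pi^2i/\hbar}$ and of the $e^{2\pi\xi_\alpha/\hbar}$. The parameters of the dynamics are therefore the modular duals of those of the curve, as predicted in [BGT2].

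The theorem also contains a regularity statement of the kind proved in [NY] and [Ku]. Solving (0.3) recursively requires a division at each step, yet every $\tau(d)$ is entire in $\kappa$.

### 2.6 Explicit equations and the Weyl group action

Write $\Xi_d=\Xi(\xi+2\pi id,\kappa)$.

**Corollary 2.7.** *Let $N$ be a parallelogram with primitive sides and area $k=\eta_1\wedge\eta_2\ge2$. Put $z=\exp\bigl(2\pi(\xi_1+\xi_3)/k\hbar\bigr)$. Then*

$$(1+z)\,\Xi_{\epsilon_3-\epsilon_4}\,\Xi_{\epsilon_2-\epsilon_1}=\Xi_0\,\Xi_{\epsilon_2+\epsilon_3-\epsilon_1-\epsilon_4}+z\,\Xi_{\epsilon_2-\epsilon_4}\,\Xi_{\epsilon_3-\epsilon_1}.$$

*In particular, (0.2) holds for every $\hbar>0$.*

*Proof.* By meromorphy we may assume that $\xi$ is generic. Take $m=\eta_1/k$, so that $w=\epsilon_2-\epsilon_4$. The numbers $m\wedge n$ at the four vertices are congruent modulo $\mathbb Z$. Hence $E(\theta m)$ commutes with $H(\xi,0)$ up to a scalar, and it preserves $V_0$. The proof of (2.7) therefore applies to $Z$ with this $m$.

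Use the notation of (0.3) with $d=-\epsilon_1-\epsilon_4$. Since $b_3=-b_1$ and $h_1+h_3=k$, we get

$$\frac{Z_{12}Z_{34}}{Z_{14}Z_{23}}=\frac1{\Lambda_m(\epsilon_3-\epsilon_1)}=z.$$

Equation (0.3) at $\kappa=0$ now gives $Z_{13}Z_{24}=(1+z)Z_{14}Z_{23}$. Dividing (0.3) by $Z_{14}Z_{23}$ proves the stated relation.

For (0.2), take the vertices $v_0=(0,-1),(1,0),(0,1),(-1,0)$, so that $k=2$. Translating $x$ and $y$ and rescaling $H$ gives

$$\Xi(\xi,\kappa)=D\bigl(\xi_1+\xi_3,\ e^{-(\xi_1+\xi_2)/2}\kappa\bigr).$$

Under this substitution the relation becomes (0.2). □

**Example 2.8.** At $\hbar=2\pi$, the coefficient of $\kappa$ in $D$ is $t(\mu)=\mu/\bigl(8\pi(e^{\mu/2}-1)\bigr)$ [KMZ]. It satisfies

$$(1+e^{\mu/2})\bigl(t(\mu+2\pi i)+t(\mu-2\pi i)\bigr)=2(1-e^{\mu/2})\,t(\mu),$$

which is the first order of (0.2). □

**Example 2.9.** Let $N=[-1,1]^2$, the polygon of $q$-Painlevé VI, and let $\xi$ be real. The quadratic form of $H$ is

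$$\sum_{j=-1}^1\int F_j(X)\,|\psi(x-ij\hbar/2)|^2\,dx,$$

where $F_j$ is the Laurent polynomial formed from the $j$-th row of coefficients. Let $X+a$ divide $F_1$ and let $X+b$ divide $F_{-1}$, with $a,b>0$.

A quotient of two Faddeev dilogarithms, multiplied by a plane wave, gives a function $G$ with $|G|=1$ on $\mathbb R$ and

$$|G(x\mp i\hbar/2)|^2=\Bigl(\frac{X+b}{X+a}\Bigr)^{\pm1}.$$

Both $G$ and $G^{-1}$ are bounded and holomorphic for $|\operatorname{Im}x|\le\hbar/2$. Multiplication by $G$ is therefore unitary on $L^2$, preserves $Q$, and exchanges the two factors. So it preserves $\Xi$.

This is a reflection in Hasegawa's quantum birational action. Together with its counterpart in $y$ and the permutations within each edge, it generates $W(D_5)$ on the parameters [KMN]. By Theorem 2.5, the invariance extends to all complex $\xi$. The translations $\xi\mapsto\xi+2\pi id$, taken modulo (2.4), form a lattice of rank five, and Theorem 2.6 gives the bilinear equations that $\Xi$ satisfies along it. □
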